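\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bP{\mathbb{P}}
\newcommand\bE{\mathbb{E}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\Var{\operatorname{Var}}

\begin{document}

\title[Logarithmic delay in a random medium]
{On the logarithmic delay of Fisher--KPP fronts in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the analogue of Bramson's logarithmic correction for the
Fisher--KPP equation on the line whose reaction rate is random with
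finite range of dependence, under the usual condition on the speed.
The coefficient $3/2$ is replaced by $1/2+2\kappa$, where $\kappa$ is
the exponent governing solutions of the heat equation that vanish on a
Brownian trajectory. For nonconstant i.i.d.\ rates the new coefficient
is strictly larger than $3/2$, and the delay has Gaussian fluctuations
of order $\sqrt{\ln t}$. The same holds for the extreme particle of
branching Brownian motion in the medium. A central limit theorem for
the logarithm of the conditional probability that one Brownian motion
stays above another is part of the proof.
\end{abstract}

\maketitle

\mysection{Main results}

Let $\xi(x)$, $x\in\bR$, be a right-continuous random process, called
the medium. Let $g\in C^{2}[0,1]$ satisfy $g(0)=g(1)=0$, $g'(0)=1$,
and $0<g(u)\leq u$ on $(0,1)$. We study the Fisher--KPP equation and
its linearization,
\begin{equation}\label{kpp}
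\partial_{t}u=(1/2)D^{2}u+\xi(x)g(u),\qquad
\partial_{t}\bar u=(1/2)D^{2}\bar u+\xi(x)\bar u ,
\end{equation}
where $D=\partial/\partial x$. Both start from the same nonrandom
Borel function $u_{0}$ with values in $[0,1]$, which vanishes on
$(0,\infty)$ and is positive on a set of positive measure. The two
fronts are
$$
m(t)=\sup\{x:u(t,x)\geq1/2\},\qquad
\bar m(t)=\sup\{x:\bar u(t,x)\geq1/2\}.
$$
We write $\bP,\bE$ for the probability and expectation over the medium.

\begin{assumption}\label{as1}
There are constants $0<\xi_{-}\leq\xi_{+}$ with
$\xi_{-}\leq\xi\leq\xi_{+}$. The law of $\xi$ is invariant under
integer shifts. The families $\{\xi(x):x\leq0\}$ and
$\{\xi(x):x\geq1\}$ are independent.
\end{assumption}

Any finite range of dependence reduces to this one by scaling. For
$\gamma>\xi_{+}$ the Riccati equation
\begin{equation}\label{ric}
b'=b^{2}-2(\gamma-\xi)
\end{equation}
has exactly one solution on $\bR$ with values in $[b_{-},b_{+}]$, where
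$b_{\pm}=\sqrt{2(\gamma-\xi_{\mp})}$. Put
$$
\Phi_{\gamma}(x)=\int_{0}^{x}b(y)\,dy,\qquad
\mu(\gamma)=\bE\Phi_{\gamma}(1).
$$
The function $\exp(\gamma t-\Phi_{\gamma}(x))$ solves the linear
equation and travels with speed $\gamma/\mu(\gamma)$. Also
$\mu''<0$ (see Section \ref{sapp} for these facts).

\begin{assumption}\label{as2}
The infimum of $\gamma/\mu(\gamma)$ over $(\xi_{+},\infty)$ is attained.
\end{assumption}

From now on $\gamma$ is the minimizer, so that
$\gamma\mu'(\gamma)=\mu(\gamma)$. We write $\Phi=\Phi_{\gamma}$,
$\mu=\mu(\gamma)$, and $v=\gamma/\mu$. For $s\in\bR$ define $X(s)$ and
$U(s)$ by
$$
\Phi(X(s))=\gamma s,\qquad U(s)=(\partial_{\gamma}\Phi_{\gamma})(X(s))-s .
$$
The comparison principle gives
\begin{equation}\label{triv}
u(t,x)\leq\bar u(t,x)\leq e^{\gamma t-\Phi(x)},
\end{equation}
and $X(t)$ plays the role that $vt$ plays in a homogeneous medium.
Finally, define nonnegative constants $\sigma,\beta,\rho$ by
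$$
\sigma^{2}=-v\mu''(\gamma),\qquad
\beta^{2}=\lim_{s\to\infty}\frac{\Var U(s)}{\sigma^{2}s},\qquad
\rho^{2}=\lim_{s\to\infty}\frac{\Var X(s)}{s}.
$$
The limits exist by Lemma \ref{lblocks}.

The next theorem is the goal of the paper. The constants
$\kappa=\kappa(\beta)$ and $\varsigma=\varsigma(\beta)$ in it are
defined in Theorem \ref{twall}.

\begin{theorem}\label{tmain}
Under Assumptions \ref{as1} and \ref{as2}, as $t\to\infty$, in
distribution
\begin{equation}\label{clt1}
\frac{X(t)-m(t)-\mu^{-1}(1/2+2\kappa)\ln t}{\sqrt{\ln t}}\to
\cN\Big(0,\frac{2\varsigma^{2}}{\mu^{2}}
+\frac{(1/2+2\kappa)\rho^{2}}{\gamma}\Big),
\end{equation}
\begin{equation}\label{clt2}
\frac{\bar m(t)-m(t)-2\kappa\mu^{-1}\ln t}{\sqrt{\ln t}}\to
\cN\Big(0,\frac{2\varsigma^{2}}{\mu^{2}}
+\frac{2\kappa\rho^{2}}{\gamma}\Big).
\end{equation}
Here $1/2+2\kappa\geq3/2+\beta^{2}/(8\pi)$, and both variances are
positive if $\beta>0$. We have $\beta>0$ whenever $\xi=\xi_{k}$ on
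$[k,k+1)$ with nonconstant i.i.d.\ $\xi_{k}$.
\end{theorem}

For constant $\xi$ Bramson \cite{Br} proved that
$m(t)=vt-\frac{3}{2\mu}\ln t+O(1)$. The coefficient $3/2$ persists in
periodic media \cite{HNRR}, \cite{LTZ}. In random media the speed $v$
was found by G\"artner and Freidlin (see \cite{Fr}). \v Cern\'y and
Drewitz \cite{CD} on the lattice, and Drewitz and Schmitz \cite{DS} on
the line, proved invariance principles for the fronts and the bound
$\bar m(t)-m(t)=O(\ln t)$. Assumption \ref{as2} is the velocity
condition of these papers. They left open the actual size of
$\bar m-m$, which \eqref{clt2} determines.

For some media the front has logarithmic width along a sequence of
times \cite{CDS}. For the associated branching processes, tightness of
the extreme particle was proved in \cite{CDO} and \cite{Kb}. The
closest earlier work on spatially random media is Kriechbaum's
\cite{Kb}. His centering contains the logarithm of a barrier
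probability that depends on the medium. To our knowledge neither the
coefficient of $\ln t$ nor the fluctuations have been identified
before. For branching random walks whose environment is i.i.d.\ in
\emph{time}, Mallein and Mi\l o\'s \cite{MM2} found a correction of the
same form $1/2+2\kappa$, with an error $o(\ln t)$ in probability.

Our proof also covers branching Brownian motion. Start one particle at
the origin, let a particle at $x$ split in two at rate $\xi(x)$, and
let $Z_{t}$ be the position of the leftmost particle at time $t$.

\begin{theorem}\label{tbbm}
Under Assumptions \ref{as1} and \ref{as2} and the joint law of the
medium and the particles, \eqref{clt1} holds with $Z_{t}-X(-t)$ in
place of $X(t)-m(t)$.
\end{theorem}

The idea behind these theorems comes from Krylov \cite{Kr}. He showed
that a solution of the heat equation vanishing on a Brownian trajectory
with large enough diffusion coefficient has zero normal derivative
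there, almost surely at each fixed time. His proof uses a Girsanov
shift by a multiple of $\sqrt s$, which costs a fixed amount on each of
a positive fraction of the geometric time scales. The same boundary
problem is hidden in \eqref{kpp}. As in \cite{Br} and \cite{HNRR}, the
nonlinearity acts like a Dirichlet condition near $X(t)$. Seen from
the diffusion that represents the solution, this boundary is the graph
of $U$, which is close to a Brownian path.

To describe the boundary problem, let $B$ and $W$ be independent
standard Wiener processes, and for real $n\geq0$ set
$$
F_{n}=-\ln P\big(B_{s}\geq\beta W_{s}\ \text{for all}\ s\in[1,e^{n}]
\mid W\big).
$$

\begin{theorem}\label{twall}
For every $\beta\geq0$ there are finite constants $\kappa$ and
$\varsigma\geq0$ such that $(F_{n}-\kappa n)/\sqrt n\to
\cN(0,\varsigma^{2})$ in distribution. Moreover,
\begin{equation}\label{lower}
\kappa\geq\frac12+\frac{\beta^{2}}{16\pi},\qquad
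\varsigma^{2}\geq\frac{\beta^{2}(1+\beta^{2})}{8\pi},
\end{equation}
with equalities if $\beta=0$.
\end{theorem}

The vanishing of the normal derivative in \cite{Kr} corresponds to
$\kappa>1/2$ for large $\beta$. The existence of the exponent and the
inequality $\kappa>1/2$ for all $\beta>0$ are due to Mallein and
Mi\l o\'s \cite{MM1}. What we add is the central limit theorem and the
explicit bounds.

The link between $F_{n}$ and \eqref{kpp} is an estimate of the time the
front needs to pass from one point to another. For large $t$ put
$$
\ell=\lceil\ln^{100}t\rceil,\qquad r=\ln^{4}\ell,
$$
so that $r$ is of order $(\ln\ln t)^{4}$. Let $[n_{0},n_{1}]$ be either
$[\ell,\lfloor t\rfloor-\ell]$ or $[\ell-\lfloor t\rfloor,-\ell]$. Call
a pair of integers $(i,j)$ \emph{admissible} if $n_{0}-i$ and $j-n_{1}$
belong to $[\ell/2,2\ell]$. Throughout, $N$ denotes finite positive
nonrandom constants that do not depend on $t$ and may change from line
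to line.

\begin{theorem}\label{tpass}
Let Assumptions \ref{as1} and \ref{as2} hold. For each large $t$, on an
extension of the probability space, there are a random variable $F^{t}$
distributed as $F_{2\ln t}$ and an event $\Omega_{t}$, with
$\bP(\Omega_{t})\to1$, for which the quantities
$$
\bar\Delta=(2\gamma)^{-1}\ln t,\qquad\Delta=\bar\Delta+F^{t}/\gamma
$$
have the following properties.

(i) On $\Omega_{t}$ we have $\Delta\leq N\ln t$. If $(i,j)$ is
admissible and $u$ starts from $u_{0}(x-X(i))$, then on $\Omega_{t}$
\begin{align}
u(s,X(j))&\leq e^{-r}&&\text{for }0<s\leq j-i+\Delta-Nr,\label{up}\\
u(s,X(j))&\geq1-o(1)&&\text{for }s\geq j-i+\Delta+Nr,\label{low}
\end{align}
where $o(1)$ is nonrandom and tends to zero as $t\to\infty$. The same
holds with $\bar u,\bar\Delta$ in place of $u,\Delta$.

(ii) Let a nonrandom interval $[s,s']$ lie on the same side of the
origin as $[n_{0},n_{1}]$ without overlapping it. Then $X(s')-X(s)$
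differs by at most $N$ from a random variable independent of $F^{t}$.
\end{theorem}

\begin{remark}
Let $\langle\cdot\rangle=\bE\int_{0}^{1}\cdot\,dx$. Assumption
\ref{as2} holds if $\xi_{+}<2\langle\xi\rangle$. Indeed, \eqref{ric}
gives $\mu^{2}\leq\langle b^{2}\rangle=2(\gamma-\langle\xi\rangle)$.
The function $\psi=\partial_{\gamma}b$ satisfies
$(\ln\psi)'=2b-2/\psi$, so that
$\mu'=\langle\psi\rangle\geq\langle1/\psi\rangle^{-1}=1/\mu$. Hence
$\gamma\mu'/\mu>1$ for $\gamma<2\langle\xi\rangle$, while
$\gamma\mu'/\mu\leq\gamma/b_{-}^{2}<1$ for large $\gamma$.
\end{remark}

\begin{remark}
By \eqref{clt2}, $(\bar m(t)-m(t))/\ln t\to2\kappa/\mu$ in probability.
If $\beta>0$, no nonrandom centering makes $\bar m-m$ tight. We make no
claim about almost sure limits, nor about media for which Assumption
\ref{as2} fails.
\end{remark}

Section \ref{smain} derives Theorems \ref{tmain} and \ref{tbbm} from
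Theorems \ref{twall} and \ref{tpass}, which are proved in Sections
\ref{swall} and \ref{spass}. The facts about the medium that we use are
collected in Section \ref{sapp}.

\mysection{Proof of Theorems \protect\ref{tmain} and
\protect\ref{tbbm}}\label{smain}

Both $u$ and $\bar u$ solve an equation
$\partial_{t}u=(1/2)D^{2}u+cu$ with $0\leq c\leq\xi_{+}$. Compare them
with the solution of the heat equation that has the same values at time
$s-1$. The explicit heat kernel then gives, for each $x_{0}$,
\begin{equation}\label{harn}
u(s,y)\leq N(x_{0})u(s+1,x),\qquad s\geq1,\quad|x-y|\leq x_{0},
\end{equation}
and likewise for $\bar u$. Also note that
$\gamma/b_{+}\leq X'\leq\gamma/b_{-}$.

Apply Theorem \ref{tpass} with
$[n_{0},n_{1}]=[\ell,\lfloor t\rfloor-\ell]$ and $i=0$, and work on
$\Omega_{t}$. Taking $j=\lfloor t-\Delta-Nr\rfloor$ in \eqref{low} gives
$m(t)\geq X(j)$. If $t+1-\Delta+Nr\leq j\leq\lfloor t\rfloor+\ell$, then
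\eqref{up} and \eqref{harn} give $u(t,\cdot)\leq Ne^{-r}$ on
$[X(j),X(j+1)]$. To the right of $X(\lfloor t\rfloor+\ell)$ we have
$u(t,\cdot)<1/2$ by \eqref{triv}. The same reasoning applies to
$\bar u$. Thus on $\Omega_{t}$
\begin{equation}\label{pos}
|m(t)-X(t-\Delta)|+|\bar m(t)-X(t-\bar\Delta)|\leq Nr=o(\sqrt{\ln t}).
\end{equation}

Put $G(s)=X(s)-vs$ and $\Delta_{0}=\gamma^{-1}(1/2+2\kappa)\ln t$. By
Theorem \ref{twall}, $|\Delta-\Delta_{0}|\leq\ln^{2/3}t$ with
probability tending to one. The function $G$ is Lipschitz. So
\eqref{tail}, with $\lambda=\ln\ln t$, and a union bound show that
$G(t-\Delta)-G(t-\Delta_{0})=o(\sqrt{\ln t})$ in probability. Up to
errors of this size, \eqref{pos} yields
\begin{align*}
X(t)-m(t)&=\mu^{-1}\big((1/2)\ln t+F^{t}\big)+G(t)-G(t-\Delta_{0}),\\
\bar m(t)-m(t)&=\mu^{-1}F^{t}+G(t-\bar\Delta)-G(t-\Delta_{0}).
\end{align*}
By Theorem \ref{twall}, $(F^{t}-2\kappa\ln t)/\sqrt{\ln t}\to
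\cN(0,2\varsigma^{2})$. The increments of $G$ are taken over nonrandom
intervals of lengths $\gamma^{-1}(1/2+2\kappa)\ln t$ and
$2\kappa\gamma^{-1}\ln t$. By Lemma \ref{lblocks}(ii) they are
asymptotically normal with variance $\rho^{2}$ per unit length. By
Theorem \ref{tpass}(ii) each is, up to a bounded error, independent of
$F^{t}$. This gives \eqref{clt1} and \eqref{clt2}. The assertions about
the coefficient and the variances follow from \eqref{lower}.

Next let $\xi=\xi_{k}$ on $[k,k+1)$ with nonconstant i.i.d.\ $\xi_{k}$.
Pick $c\neq\gamma/2$ in the support of their law and put
$b_{c}=\sqrt{2(\gamma-c)}$. For all $n$ and $\varepsilon>0$, with
positive probability $|\xi-c|\leq\varepsilon$ on $[0,2n]$. On this
event \eqref{ric} and \eqref{psichi} show that on $[0,n]$
$$
|b-b_{c}|+|\psi-1/b_{c}|\leq N\varepsilon+Ne^{-n/N},
$$
where $\psi=\partial_{\gamma}b$. Since $1/b_{c}\neq b_{c}/\gamma$, the
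process $U(s)=\int_{0}^{X(s)}(\psi-b/\gamma)\,dx$ is not bounded by a
constant. Hence $\beta>0$ by Lemma \ref{lblocks}(ii), and Theorem
\ref{tmain} follows.

For Theorem \ref{tbbm} take $g(u)=u(1-u)$ and $u_{0}=I_{(-\infty,0]}$.
By McKean's representation (see \cite{Mc}, \cite{DS}), the conditional
probability of $\{Z_{t}\leq X(i)\}$ given the medium is $u(t,0)$, where
$u$ starts from $u_{0}(x-X(i))$. Apply Theorem \ref{tpass} with
$[n_{0},n_{1}]=[\ell-\lfloor t\rfloor,-\ell]$ and $j=0$. On $\Omega_{t}$
this probability is at most $e^{-r}$ for
$i=\lfloor-t+\Delta-Nr\rfloor$ and at least $1-o(1)$ for
$i=\lceil-t+\Delta+Nr\rceil$. Hence $|Z_{t}-X(-t+\Delta)|\leq Nr$ with
probability tending to one. We finish as after \eqref{pos}, using the
increment of $G$ over $[-t,-t+\Delta_{0}]$. \qed

\mysection{Proof of Theorem \protect\ref{twall}}\label{swall}

In this section $P,E$ refer to $B$, and $\bP,\bE$ refer to $W$. For a
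function $h$ on $[0,\infty)$ write $\hat h(s)=e^{-s/2}h(e^{s})$. Then
$\hat B$ and $\hat W$ are stationary Ornstein--Uhlenbeck processes with
covariance $e^{-|s-s'|/2}$. For a compact interval $I$ and a continuous
function $f$ put
$$
\cE(I,f)=-\ln P(\hat B\geq f\text{ on }I),\qquad
F(I)=\cE(I,\beta\hat W).
$$
These quantities are finite and increase with $I$, and
$F_{n}=F([0,n])$. For $h$ in the Cameron--Martin space we write
$\|h\|^{2}=\int|h'|^{2}ds$ and $\langle B,h\rangle=\int h'\,dB$.

The shift we use is that of \cite{Kr}. For $I=[p,q]$ let $h_{I}$ be the
continuous function that equals $\sqrt s$ on $[e^{p},e^{q}]$, is linear
on $[0,e^{p}]$ with $h_{I}(0)=0$, and is constant after $e^{q}$. Then
$\hat h_{I}=1$ on $I$. Since $h_{I}$ is concave, $\nu=-dh_{I}'$ is a
nonnegative measure on $[e^{p},e^{q}]$, and
\begin{equation}\label{hI}
\langle B,h_{I}\rangle=\int B_{s}\,\nu(ds),\qquad
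\int\sqrt s\,\nu(ds)=\|h_{I}\|^{2}=1+|I|/4 .
\end{equation}

The use of $\hat B$ and of subadditivity, as in part (i) below, follows
\cite{MM1}.

\begin{lemma}\label{lE}
(i) If $I$ and $J$ are adjacent, then
$\cE(I\cup J,f)\leq\cE(I,f)+\cE(J,f)$.

(ii) If $I,J\subset K$ are at distance at least $d>0$, then
$$
\cE(I,f)+\cE(J,f)\leq(1+e^{-d/2})\cE(K,f).
$$

(iii) Let $E_{f}$ be the expectation conditioned on
$\{\hat B\geq f\text{ on }I\}$. Then
\begin{equation}\label{gir}
\cE(I,f-\hat h)\leq\cE(I,f)-E_{f}\langle B,h\rangle+\|h\|^{2}/2,
\end{equation}
\begin{equation}\label{lip}
|\cE^{1/2}(I,f-\hat h)-\cE^{1/2}(I,f)|\leq\|h\|.
\end{equation}
In particular, for any constant $c$
\begin{equation}\label{lipc}
|\cE^{1/2}(I,f+c)-\cE^{1/2}(I,f)|\leq|c|\sqrt{1+|I|}.
\end{equation}
\end{lemma}

\begin{proof}
Increasing functions of a Gaussian vector with nonnegative covariances
are nonnegatively correlated \cite{Pi}. Approximating by finitely many
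times gives (i).

For (ii) we use Nelson's hypercontractive inequality \cite{Ne}: if
$\zeta_{1},\zeta_{2}$ are jointly Gaussian standard variables with
correlation $\varrho\geq0$, then
$$
E\varphi_{1}(\zeta_{1})\varphi_{2}(\zeta_{2})\leq
\|\varphi_{1}(\zeta_{1})\|_{1+\varrho}\,
\|\varphi_{2}(\zeta_{2})\|_{1+\varrho}.
$$
Let $\zeta_{1},\zeta_{2}$ be the values of $\hat B$ at the facing ends
of $I$ and $J$. Let $\varphi_{k}(\zeta_{k})$ be the conditional
probability, given $\zeta_{k}$, that $\hat B\geq f$ on the corresponding
interval. By the Markov property the left-hand side is the probability
that $\hat B\geq f$ on both. Since
$\varphi_{k}^{1+\varrho}\leq\varphi_{k}$ and $\varrho\leq e^{-d/2}$, we
get (ii).

The Cameron--Martin formula gives
$$
e^{-\cE(I,f-\hat h)}=e^{-\cE(I,f)}
E_{f}\exp(\langle B,h\rangle-\|h\|^{2}/2),
$$
and \eqref{gir} follows from Jensen's inequality. For all real $\lambda$
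$$
\lambda E_{f}\langle B,h\rangle\leq\ln E_{f}e^{\lambda\langle B,h\rangle}
\leq\cE(I,f)+\lambda^{2}\|h\|^{2}/2,
$$
so that $|E_{f}\langle B,h\rangle|\leq\|h\|\sqrt{2\cE(I,f)}$. The
right-hand side of \eqref{gir} is therefore at most
$(\cE^{1/2}(I,f)+\|h\|/\sqrt2)^{2}$. By symmetry we get \eqref{lip},
and $h=-ch_{I}$ gives \eqref{lipc}.
\end{proof}

\emph{Moments.} By \eqref{lip}, $F^{1/2}(I)$ is a function of $W$ that
is Lipschitz with constant $\beta$ in Cameron--Martin directions. Such
a function deviates from its mean by more than $\beta\lambda$ with
probability at most $2e^{-\lambda^{2}/2}$ (see \cite{Bo}). By Lemma
\ref{lE}(i) and stationarity it follows that
\begin{equation}\label{mom}
\|F(I)\|_{4}\leq N(1+|I|),\qquad\|F(I)-\bE F(I)\|_{4}\leq N\sqrt{1+|I|}.
\end{equation}

\emph{Approximate additivity.} Let $n=kp\geq2$, where $k$ is an integer
and $p>4\ln n$. Put $I_{i}=[(i-1)p+4\ln n,ip]$. We have
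$F(I_{1})\leq F_{p}$, and for $2\leq i\leq k$ Lemma \ref{lE}(ii) gives
$$
F_{(i-1)p}+F(I_{i})\leq F_{ip}+n^{-2}F_{n}.
$$
Hence $\sum_{i}F(I_{i})\leq(1+kn^{-2})F_{n}$. By Lemma \ref{lE}(i),
$F_{n}$ is at most $\sum_{i}F(I_{i})$ plus the values of $F$ on $k$ gaps
of length $4\ln n$. Together with \eqref{mom} this gives
\begin{equation}\label{add}
\Big\|F_{n}-\sum_{i=1}^{k}F(I_{i})\Big\|_{2}\leq Nk\ln n,\qquad
\|F_{p}-F(I_{1})\|_{2}\leq N\ln n.
\end{equation}
The $F(I_{i})$ are identically distributed. They are also almost
independent: a function of the past of $\hat W$ and a function of its
future, separated by a gap $4\ln n$, have correlation at most $n^{-2}$
in absolute value.

\emph{The limit theorem.} By subadditivity $\kappa=\lim\bE F_{n}/n$
exists. For $k=2$, \eqref{add} gives
$|\bE F_{2p}-2\bE F_{p}|\leq N\ln p$. Summing along $p,2p,4p,\dots$ we
get $|\bE F_{p}-\kappa p|\leq N\ln p$.

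Put $\varsigma_{n}=(n^{-1}\Var F_{n})^{1/2}$. From \eqref{mom},
\eqref{add}, and the correlation bound,
$$
|\varsigma_{kp}-\varsigma_{p}|\leq N\sqrt{k/p}\,\ln(kp).
$$
The case $k=2$ shows that
$\varsigma^{*}(p)=\lim_{j}\varsigma_{2^{j}p}$ exists and that
$|\varsigma^{*}(p)-\varsigma_{p}|\leq Np^{-1/2}\ln p$ for large $p$.
Fixing $k$ and taking $p=2^{j}\to\infty$ shows that
$\varsigma^{*}(k)=\varsigma^{*}(1)=:\varsigma$ for every integer $k$.
Since $\|F_{n}-F_{\lfloor n\rfloor}\|_{2}\leq N$, we obtain
$\varsigma_{n}\to\varsigma$ along the reals.

Now take $k=\lfloor n^{1/4}\rfloor$. The error in \eqref{add} is
$o(\sqrt n)$. The characteristic function of $\sum_{i}F(I_{i})$ differs
by at most $Nkn^{-2}$ from that of a sum of $k$ independent copies of
$F(I_{1})$. That sum has variance $\varsigma^{2}n+o(n)$, and by
\eqref{mom} the fourth central moments of its terms add up to at most
$Nn^{2}/k$. Lyapunov's theorem gives the asserted convergence.

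\emph{The lower bounds.} Let $I=[0,n]$, $h=h_{I}$, $f=\beta\hat W$, and
$c=\sqrt{(1+\beta^{2})/(2\pi)}$. For $s\in[1,e^{n}]$, positive
correlation gives
$$
E_{f}B_{s}=E_{f}\max(B_{s},\beta W_{s})\geq E\max(B_{s},\beta W_{s}).
$$
The last expression has mean $c\sqrt s$ over $W$. By \eqref{hI},
$\bE E_{f}\langle B,h\rangle\geq c\|h\|^{2}$. Write $F_{n}=F_{n}[W]$.
For $\varepsilon\geq0$, inequality \eqref{gir} yields
\begin{equation}\label{shift}
\bE F_{n}[W-\varepsilon h]\leq\bE F_{n}
-\big(\varepsilon\beta c-\varepsilon^{2}\beta^{2}/2\big)\|h\|^{2}.
\end{equation}
The left-hand side equals
$\bE F_{n}\exp(-\varepsilon\langle W,h\rangle-\varepsilon^{2}\|h\|^{2}/2)$.
Comparing derivatives at $\varepsilon=0$ gives
$\bE F_{n}\langle W,h\rangle\geq\beta c\|h\|^{2}$. Hence
$\Var F_{n}\geq\beta^{2}c^{2}\|h\|^{2}\geq\beta^{2}c^{2}n/4$, which is
the second bound in \eqref{lower}.

Since $B-\beta W$ is a multiple of a Wiener process, the arcsine law
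gives
\begin{equation}\label{ann}
\bE e^{-F_{n}}=\pi^{-1}\arcsin e^{-n/2}\leq e^{-n/2}.
\end{equation}
By the Cameron--Martin formula and Jensen's inequality,
$$
-\ln\bE e^{-F_{n}}\leq\bE F_{n}[W-\varepsilon h]+\varepsilon^{2}\|h\|^{2}/2.
$$
Insert \eqref{shift} with $\varepsilon=\beta c/(1+\beta^{2})$. We get
$\bE F_{n}\geq n/2+\beta^{2}\|h\|^{2}/(4\pi)$, which gives the first
bound in \eqref{lower}. If $\beta=0$, then $F_{n}$ is nonrandom and
equals $n/2+O(1)$ by \eqref{ann}. \qed

\mysection{Proof of Theorem \protect\ref{tpass}}\label{spass}

Throughout this section $t$ is large, and $P,E$ are computed with the
medium fixed. As in \cite{Fr}, \cite{CD}, \cite{DS}, and \cite{Kb}, we
work with the hitting times of a tilted process. Here it is the
diffusion
$$
dY_{s}=dw_{s}-b(Y_{s})\,ds,
$$
where $w$ is a Wiener process. Let $H_{k}$ be the first time $Y$,
started to the right of $X(k)$, reaches $X(k)$. Put
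$$
\eta_{k}=H_{k-1}-H_{k},\qquad R(i,k)=\sum_{i<p\leq k}(1-\eta_{p}).
$$
The $\eta_{k}$ are independent, and $Ee^{\eta_{k}/N}\leq N$ because
$b\geq b_{-}$. Let $\psi$ and $\chi$ be as in \eqref{psichi} and put
$V(s)=\int_{0}^{X(s)}\chi\,dx$. By \eqref{ode} and It\^o's formula,
applied to primitives of $\psi$ and $\chi$,
$$
E\eta_{k}=1+U(k)-U(k-1),\qquad
E(\eta_{k}-E\eta_{k})^{2}=V(k)-V(k-1)\in[N^{-1},N].
$$
By Theorem \ref{tsakh}, for any $i<j$ there is a Wiener process $B$ with
\begin{equation}\label{coup}
P\Big(\max_{i\leq k\leq j}\big|R(i,k)+U(k)-U(i)-B_{V(k)-V(i)}\big|
\geq\lambda\Big)\leq N(j-i)e^{-\lambda/N}.
\end{equation}

For a function $f$ on an interval $[0,L]$ write
\begin{equation}\label{bridge}
\begin{gathered}
f^{\circ}(s)=(1-s/L)\big(f(s)-f(0)\big)-(s/L)\big(f(L)-f(s)\big),\\
\omega(s)=\sqrt{s(L-s)/L}.
\end{gathered}
\end{equation}
If $B$ is a Wiener process, then $B^{\circ}$ is independent of $B_{L}$.
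A computation of covariances shows that $B^{\circ}(s)/\omega(s)$, as a
function of $\ln(s/(L-s))$, has the law of $\hat B$. We say that $f$ is
\emph{$\lambda$-regular} on an interval if
$|f(s)-f(s')|\leq\lambda\sqrt{1+|s-s'|}$ there. On $[0,L]$ this implies
$|f^{\circ}|\leq2\lambda(1+\omega)$.

Let $L=n_{1}-n_{0}$. Apply Lemma \ref{lapprox} to $U$ on
$[n_{0},n_{1}]$, and let $W$ be the resulting Wiener process on $[0,L]$.
We regard $W$ as part of the medium. Let $O$ be $W^{\circ}/\omega$ as a
function of $\ln(s/(L-s))$, and define
$$
F^{t}=\cE([-\ln t,\ln t],\beta O).
$$
Then $F^{t}$ is distributed as $F_{2\ln t}$. Assertion (ii) of the
theorem follows from Lemma \ref{lblocks}(i) and the last statement of
Lemma \ref{lapprox}.

Introduce
\begin{align*}
\Pi(K)&=P\big(R(n_{0},k)\geq-K\text{ for }n_{0}\leq k\leq n_{1},\
R(n_{0},n_{1})\leq K\big),\\
\bar\Pi(K)&=P\big(|R(n_{0},n_{1})|\leq K\big).
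\end{align*}

\begin{lemma}\label{lPi}
With $\bP$-probability tending to one, $\Delta\leq N\ln t$ and, for
$\sqrt\ell\leq K\leq\ell^{2}$,
$$
|\ln\Pi(K)+\gamma\Delta|\leq r,\qquad
|\ln\bar\Pi(K)+\gamma\bar\Delta|\leq r.
$$
\end{lemma}

\begin{proof}
In this proof we write $U(s)$, $V(s)$, $R(k)$ for
$U(n_{0}+s)-U(n_{0})$, $V(n_{0}+s)-V(n_{0})$, $R(n_{0},n_{0}+k)$. By
\eqref{tail}, Lemma \ref{lapprox}, and Theorem \ref{twall}, the
following hold with probability tending to one, and we assume them. The
functions $U$, $V-\sigma^{2}s$, and $W$ are $(\ln t)$-regular on
$[0,L]$. Moreover,
$$
U(L)^{2}\leq t\ln\ell,\qquad F^{t}\leq N\ln t,\qquad
|U^{\circ}-\beta\sigma W^{\circ}|\leq N(1+\omega)^{4/5}\ln t .
$$
Put $\sigma_{1}^{2}=V(L)/L$ and $c(k)=V(k)/\sigma_{1}^{2}$. Then
$$
|\sigma_{1}-\sigma|\leq Nt^{-1/2}\ln t,\qquad
|c(k)-k|=|V^{\circ}(k)|/\sigma_{1}^{2}\leq N(1+\omega(k))\ln t.
$$

By \eqref{coup} and scaling there is a Wiener process $B$ on $[0,L]$
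such that, outside an exceptional event of $P$-probability at most
$\exp(-\ln^{3/2}t)$, the process $B$ is $(\ln t)$-regular and
$$
\max_{k}|R(k)+U(k)-\sigma_{1}B_{c(k)}|\leq\ln^{2}t.
$$
Let $\zeta=\sigma_{1}B_{L}-U(L)$, and note that
$\sigma_{1}B_{s}-U(s)=\sigma_{1}B^{\circ}(s)-U^{\circ}(s)+s\zeta/L$.
Combining the above estimates, outside the exceptional event we have for
all $s\in[0,L]$
\begin{equation}\label{star}
\big|R(\lfloor s\rfloor)-\sigma_{1}(B^{\circ}-\beta W^{\circ})(s)
-s\zeta/L\big|\leq N(1+\omega(s))^{4/5}\ln^{2}t.
\end{equation}
In particular $|R(L)-\zeta|\leq N\ln^{2}t$. Since
\begin{equation}\label{window}
P(|\zeta|\leq1)\geq\ell^{-N}t^{-1/2},\qquad
P(|\zeta|\leq2\ell^{2})\leq N\ell^{2}t^{-1/2},
\end{equation}
the assertion about $\bar\Pi$ follows.

We remain outside the exceptional event. If the event defining
$\Pi(\ell^{2})$ occurs, then \eqref{star} gives
\begin{equation}\label{nec}
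|\zeta|\leq2\ell^{2},\qquad B^{\circ}-\beta W^{\circ}\geq-\omega/\ln t
\quad\text{on }[\ell^{5},L-\ell^{5}],
\end{equation}
because $\omega\geq\ell^{5/2}/2$ on that interval. Conversely, suppose
that
\begin{equation}\label{suf}
|\zeta|\leq1,\qquad B^{\circ}-\beta W^{\circ}\geq\omega/\ln t
\quad\text{on }[\sqrt\ell,L-\sqrt\ell].
\end{equation}
On this interval $\omega^{1/5}\geq(1/2)\ln^{5}t$, so $R(k)\geq0$ there
by \eqref{star}. For the remaining $k$, regularity and \eqref{star} give
$|R(k)|\leq N\ell^{1/4}\ln^{2}t\leq\sqrt\ell$. Thus the event defining
$\Pi(\sqrt\ell)$ occurs.

The conditions on $B^{\circ}$ in \eqref{nec} and \eqref{suf} are
independent of $\zeta$. Their probabilities have the form
$\exp(-\cE(I,\beta O\mp1/\ln t))$, where $I$ is obtained from
$[-\ln t,\ln t]$ by removing two intervals of length at most $N\ln\ell$.
By \eqref{lipc} and the bound $F^{t}\leq N\ln t$,
$$
|\cE(I,\beta O\mp1/\ln t)-\cE(I,\beta O)|\leq N.
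$$
By Lemma \ref{lE}(i) and \eqref{mom}, the nonnegative variable
$F^{t}-\cE(I,\beta O)$ has mean at most $N\ln\ell$. It is therefore at
most $\ln^{2}\ell$ with probability tending to one. In view of
\eqref{window}, both \eqref{nec} and \eqref{suf} then have probability
$\exp(-\gamma\Delta+O(\ln^{2}\ell))$. This is at least $t^{-N}$, so the
exceptional event is negligible. It remains to use that $\Pi$ increases
with $K$.
\end{proof}

Let $\Omega_{t}$ be the event on which the conclusions of Lemma
\ref{lPi} hold and $U$ is $(\ln\ell)$-regular on each of the \emph{end
zones} $[n_{0}-2\ell,n_{0}]$ and $[n_{1},n_{1}+2\ell]$. By \eqref{tail},
$\bP(\Omega_{t})\to1$. From now on we work on $\Omega_{t}$. In the end
zones a crude estimate is enough.

\begin{lemma}\label{lsteer}
Let the integers $p<q$ lie in the same end zone, and let
$z,z'\in[0,9\sqrt{q-p}]$. Then the event
$$
S(p,q,z,z')=\{z+R(p,k)\geq-r\text{ for }p\leq k\leq q,\
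|z+R(p,q)-z'|\leq r\}
$$
has probability at least $\exp(-N\ln^{3}\ell)$.
\end{lemma}

\begin{proof}
Put $s_{k}=V(k)-V(p)$ and $f_{k}=U(k)-U(p)$. Take $B$ from \eqref{coup}
and use the notation \eqref{bridge} on $[0,s_{q}]$. The event
$|z+B_{s_{q}}-f_{q}-z'|\leq1$ has probability at least
$\exp(-N\ln^{2}\ell)$. Regularity of $U$ gives
$$
f_{k}-(s_{k}/s_{q})f_{q}\leq N\omega(s_{k})\ln\ell,\qquad p<k<q.
$$
The numbers $\ln(s_{k}/(s_{q}-s_{k}))$, $p<k<q$, lie in an interval of
length $N\ln\ell$. By \eqref{lipc} with $f=0$ and $c=N\ln\ell$, the
inequalities $B^{\circ}(s_{k})\geq f_{k}-(s_{k}/s_{q})f_{q}$ all hold
with probability at least $\exp(-N\ln^{3}\ell)$.

These two events are independent. On their intersection
$$
z+B_{s_{k}}-f_{k}\geq z+(s_{k}/s_{q})(z'-z-1)\geq-1,\qquad p\leq k\leq q.
$$
The error in \eqref{coup} exceeds $r-1$ with probability at most
$N\ell e^{-r/N}$, which is negligible because $r=\ln^{4}\ell$.
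\end{proof}

We also need a standard growth property. By \cite{AW}, a solution of
$\partial_{s}u=(1/2)D^{2}u+\xi_{-}g(u)$ with values in $[0,1]$, not
identically zero, tends to one uniformly on $\{|x|\leq cs\}$ for some
$c>0$.

\begin{lemma}\label{lgrow}
There is a nonrandom function $\delta(\lambda)$, tending to zero as
$\lambda\to\infty$, with the following property. If
$u(s,y)\geq e^{-\lambda}$ for some $s,\lambda\geq1$, then
$u(s',x)\geq1-\delta(\lambda)$ for $s'\geq s+N\lambda$ and
$|x-y|\leq\lambda$. The same is true of $\bar u$.
\end{lemma}

\begin{proof}
Choose $u_{1}>0$ with $g(u)\geq u/2$ on $[0,u_{1}]$, and $x_{0}$ with
$\pi^{2}/(8x_{0}^{2})=\xi_{-}/4$. By \eqref{harn},
$u(s+1,x)\geq e^{-\lambda}/N$ for $|x-y|\leq x_{0}$. On that interval
$$
N^{-1}e^{-\lambda+\xi_{-}(s'-s-1)/4}\cos\big(\pi(x-y)/(2x_{0})\big)
$$
is a subsolution until its amplitude reaches $u_{1}$. This takes time at
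most $N\lambda$. After that we apply the comparison principle and the
result of \cite{AW}.
\end{proof}

\textbf{Proof of \eqref{up}.} Let $(i,j)$ be admissible and put
$$
q(s,x)=u(s,x)e^{\Phi(x)-\gamma(i+s)}.
$$
Define $\bar q$ from $\bar u$ in the same way. As in \eqref{triv},
$q\leq\bar q\leq1$. Also
$$
\partial_{s}q=(1/2)D^{2}q-bDq-cq,\qquad c=\xi\,(1-g(u)/u)\in[0,Nu],
$$
and $\bar q$ satisfies this equation with $c=0$. Fix $s>0$, start $Y$ at
$X(j)$, and follow the space-time path $(s-\tau,Y_{\tau})$. It reaches
$X(k)$ at time $\theta_{k}=s-H_{k}$. Define its \emph{lead} there by
$$
a_{k}=k-i-\theta_{k}.
$$
Then $a_{j}=j-i-s$, $a_{k}-a_{p}=R(p,k)$, and $q=ue^{\gamma a_{k}}$ at
$(\theta_{k},X(k))$. Since $q(0,x)=0$ for $x>X(i)$, the Feynman--Kac
formula gives, for any stopping time $H$ with values among
$H_{j},\dots,H_{i}$,
\begin{equation}\label{fk}
q(s,X(j))=E\,I_{H<s}\,q(s-H,Y_{H})
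\exp\Big(-\int_{0}^{H}c(s-\tau,Y_{\tau})\,d\tau\Big).
\end{equation}

Let $a_{j}\geq-\Delta+N_{1}r$, with $N_{1}$ to be chosen. If
$a_{j}\geq\ell$, then \eqref{up} follows from $q\leq1$. So assume that
$|a_{j}|<\ell$. Stop at the first visited $X(k)$ with $a_{k}\leq-\ell$,
or at $X(i)$ if there is none. In the first case $q\leq e^{-\gamma\ell}$
at the stopping point, because $u\leq1$. Hence
$$
q(s,X(j))\leq e^{-\gamma\ell}
+P(a_{k}>-\ell\text{ for }i\leq k\leq j,\ a_{i}<0).
$$
The exponential moments of the $\eta_{k}$ give
$|R(i,n_{0})|+|R(n_{1},j)|\leq N\ell$, except with probability
$e^{-\ell}$. If this bound and the last event both hold, then
$|a_{n_{0}}|+|a_{n_{1}}|\leq N\ell$, and the event defining
$\Pi(\ell^{2})$ occurs. By Lemma \ref{lPi},
$q(s,X(j))\leq2e^{r-\gamma\Delta}$. Thus
$u(s,X(j))\leq2e^{r-\gamma N_{1}r}\leq e^{-r}$ for a suitable $N_{1}$.

For the linear equation take $H=H_{i}$. Since
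$\bar u(\theta,\cdot)\leq e^{\xi_{+}\theta}$, we get
$$
\bar q(s,X(j))\leq e^{-(\gamma-\xi_{+})\ell}+P(|a_{i}|\leq\ell)
\leq2e^{-\ell/N}+\bar\Pi(\ell^{2}),
$$
and we conclude in the same way.

\medskip
\textbf{Proof of \eqref{low}.} By \cite{AW} and comparison,
$u(s,X(i))\geq1/2$ for $s\geq r$. A shift of time by $r$ only changes
$N$, so we assume that this holds for all $s\geq0$. By Lemma
\ref{lgrow} it suffices to find
\begin{equation}\label{goal}
s\in[1,j-i+\Delta+Nr]\quad\text{with}\quad u(s,X(j))\geq e^{-Nr}.
\end{equation}

Put $\varepsilon=e^{-(4\gamma+1)r}$. Let $\tilde u$ solve the nonlinear
equation for $s>0$, $x>X(i)$, with zero initial data and with the value
$\varepsilon$ at $x=X(i)$. By comparison, $\tilde u\leq u$ and
$\tilde u\leq\varepsilon e^{\gamma(i+s)-\Phi(x)}$. Between the times
$H_{k}$ and $H_{k-1}$ we have $Y_{\tau}\geq X(k-1)$ and
$s-\tau\leq\theta_{k}$. Therefore on this part of the path
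\begin{equation}\label{along}
\tilde u(s-\tau,Y_{\tau})\leq\varepsilon e^{\gamma(1-a_{k})}.
\end{equation}
In particular, $\tilde u\leq Ne^{-r}$ there if $a_{k}\geq-4r$. Formula
\eqref{fk}, written for $\tilde u$, gives
\begin{equation}\label{fk2}
\tilde u(s,X(j))\geq\varepsilon e^{-\gamma a_{j}}E\,I_{a_{i}<0}
\exp\Big(\gamma a_{i}-N\int_{0}^{H_{i}}\tilde u(s-\tau,Y_{\tau})\,d\tau\Big).
\end{equation}

We first use this to cross a part of the last end zone.

\begin{lemma}\label{lprop}
Let $n_{1}\leq k\leq j$, and let $u(s,X(k))\geq1/2$ for all
$s\geq s_{0}$. Then $u(s_{0}+j-k+2r,X(j))\geq e^{-Nr}$.
\end{lemma}

\begin{proof}
We may assume that $k<j$. Apply \eqref{along} and \eqref{fk2} with $k$
in place of $i$, with $s_{0}$ as the origin of time, and with
$s=j-k+2r$. Then $a_{j}=-2r$. On $S(k,j,0,0)$ we have
$a_{k}\in[-3r,-r]$, and all leads are at least $-4r$. The integral in
\eqref{fk2} is then at most $N\ell e^{-r}\leq1$. Lemma \ref{lsteer}
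finishes the proof.
\end{proof}

Consider all points $(\theta,y)$ such that, for some integer
$k\in(n_{1},j]$,
\begin{equation}\label{region}
1\leq\theta\leq k-i+\Delta+2r,\qquad X(k-1)\leq y\leq X(j)+r.
\end{equation}

\emph{Case 1: $u(\theta,y)\geq e^{-r}$ at one of these points.} Let $k'$
be the largest integer with $k'\leq j$ and $X(k')\leq y$. Then
$k'\geq k-1$ and $y-X(k')\leq r$. By Lemma \ref{lgrow},
$u(s,X(k'))\geq1/2$ for $s\geq\theta+Nr$. Lemma \ref{lprop} now gives
\eqref{goal}.

\emph{Case 2: $u<e^{-r}$ at all these points.} Take $s=j-i+\Delta$, so
that $a_{j}=-\Delta$. We restrict the expectation in \eqref{fk2} by
three conditions, listed in the order in which the path meets them.

(a) The event $S(n_{1},j,4\sqrt\ell+\Delta,0)$ occurs, and
$Y\leq X(j)+r$ up to time $H_{n_{1}}$. The second requirement fails
with probability at most $e^{-2b_{-}r}$. So by Lemma \ref{lsteer},
condition (a) has probability at least $e^{-r}$. It implies that
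$$
a_{k}\geq-\Delta-2r\quad(n_{1}\leq k\leq j),\qquad
|a_{n_{1}}-4\sqrt\ell|\leq r,\qquad H_{n_{1}}\leq3\ell.
$$
Thus this part of the path consists of points satisfying
\eqref{region}. It contributes at most $3\ell e^{-r}$ to the integral.

(b) The event defining $\Pi(\sqrt\ell)$ occurs. Together with (a) it
implies that $a_{k}\geq\sqrt\ell$ for $n_{0}\leq k\leq n_{1}$ and that
$a_{n_{0}}\leq5\sqrt\ell+r$. By \eqref{along} this part of the path
contributes at most $Nte^{-\gamma\sqrt\ell}$.

(c) The event $S(i,n_{0},0,a_{n_{0}}+2r)$ occurs. By the strong Markov
property and Lemma \ref{lsteer}, its conditional probability given (a)
and (b) is at least $e^{-r}$. It implies that $a_{i}\in[-3r,-r]$ and
$a_{k}\geq-4r$ for $i\leq k\leq n_{0}$. This part of the path lasts at
most $2\ell$ and contributes at most $N\ell e^{-r}$.

The three contributions add up to less than one. By \eqref{fk2} and
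Lemma \ref{lPi},
$$
u(s,X(j))\geq N^{-1}\varepsilon e^{\gamma\Delta-3\gamma r-2r}\,
\Pi(\sqrt\ell)\geq e^{-Nr},
$$
which is \eqref{goal}.

For $\bar u$, define $\tilde u$ by the linear equation. Then
\eqref{fk2} holds without the integral, and no division into cases is
needed. Use (a)--(c) with $\bar\Delta$ and $\bar\Pi$ in place of
$\Delta$ and $\Pi$. We still have
$\sqrt\ell\leq a_{n_{0}}\leq5\sqrt\ell+r$, and we obtain \eqref{goal}
for $\bar u$ and $\bar\Delta$. This completes the proof of Theorem
\ref{tpass}. \qed

\mysection{Appendix}\label{sapp}

We use the following consequence of Sakhanenko's strong approximation
theorem \cite{Sa}.

\begin{theorem}\label{tsakh}
Let $\zeta_{1},\dots,\zeta_{n}$ be independent and centered, with
$E\zeta_{k}^{2}\geq1/K$ and $Ee^{|\zeta_{k}|/K}\leq K$. Then there are
independent centered Gaussian variables $\zeta_{k}'$ with the same
variances such that
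$$
E\exp\Big(N^{-1}\max_{k\leq n}\Big|\sum_{p\leq k}
(\zeta_{p}-\zeta_{p}')\Big|\Big)\leq Nn,
$$
where $N$ depends only on $K$. They can be realized as functions of
$\zeta_{1},\dots,\zeta_{n}$ and an independent uniform variable.
\end{theorem}

We turn to the medium. When \eqref{ric} is solved from right to left,
the interval $[b_{-},b_{+}]$ is invariant. The difference $\delta$ of
two solutions $b,\tilde b$ satisfies $\delta'=(b+\tilde b)\delta$, so it
decays exponentially in that direction. This gives the existence and
uniqueness of $b$ for every Borel $\xi$ with values in
$[\xi_{-},\xi_{+}]$. Passing to the limit in difference quotients, we
find that $\psi=\partial_{\gamma}b$ and $\chi=-\partial_{\gamma}^{2}b$
satisfy
\begin{equation}\label{ode}
\psi'/2-b\psi=-1,\qquad\chi'/2-b\chi=-\psi^{2},
\end{equation}
\begin{equation}\label{psichi}
\psi(x)=2\int_{x}^{\infty}e^{2\Phi(x)-2\Phi(y)}dy,\qquad
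\chi(x)=2\int_{x}^{\infty}\psi^{2}(y)e^{2\Phi(x)-2\Phi(y)}dy.
\end{equation}
Both functions lie between positive constants. Also
$\mu'=\bE\int_{0}^{1}\psi\,dx$ and $\mu''=-\bE\int_{0}^{1}\chi\,dx$.

Call a measurable function $a(x)=a(x,\xi)$ \emph{local} if it is
bounded, commutes with integer shifts, and changes by at most
$Ne^{-d/N}$ when $\xi$ is changed outside $[x-d,x+d]$. By the above,
$b$, $\psi$, and $\chi$ are local. For a local $a$ with
$\bE\int_{0}^{1}a\,dx=0$ put
$$
A(x)=\int_{0}^{x}a(y)\,dy,\qquad G(s)=A(X(s)).
$$
The function $G$ is Lipschitz with a nonrandom constant. The choices
$$
a=\psi-b/\gamma,\qquad a=\chi-\sigma^{2}b/\gamma,\qquad a=1-b/\mu
$$
all have mean zero. They give $G=U$, $G=V-\sigma^{2}s$, and $G=X-vs$,
respectively.

\begin{lemma}\label{lblocks}
There is a constant $\alpha\geq0$, depending on $a$, for which the
following holds.

(i) To each nonrandom interval $I=[s,s']$ lying on one side of the
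origin one can assign a centered random variable $G_{I}$ such that
$$
|G(s')-G(s)-G_{I}|\leq N,\qquad
\big|\,\|G_{I}\|_{2}-\alpha\sqrt{|I|}\,\big|\leq N.
$$
Variables assigned to nonoverlapping intervals on the same side are
independent, even if different functions $a$ are used for different
intervals. For all real $s,s'$ and $\lambda>0$
\begin{equation}\label{tail}
\bP\big(|G(s')-G(s)|\geq\lambda\sqrt{1+|s'-s|}\big)\leq Ne^{-\lambda^{2}/N}.
\end{equation}

(ii) We have $\alpha^{2}=\lim s^{-1}\Var G(s)$, and
$G_{I}/\sqrt{|I|}\to\cN(0,\alpha^{2})$ in distribution as
$|I|\to\infty$. If $\alpha=0$, then $|G|\leq N$ almost surely.
\end{lemma}

\begin{proof}
We treat the positive half-line. The argument uses only that $b$ is
local, is bounded away from zero, and has mean $\mu$. It therefore
applies to the reflected medium as well. An interval containing the
origin is split in two for \eqref{tail}.

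Let $\cG_{k}=\sigma(\xi(x):x\leq k)$. By locality and Assumption
\ref{as1}, $\bE(a(x)\mid\cG_{k})$ is within $Ne^{-|x-k|/N}$ of $a(x)$
if $x\leq k$, and of $\bE a(x)$ if $x\geq k$. As in Gordin's method
\cite{Go}, put
$$
M_{k}=\int_{\bR}\big[\bE(a(x)\mid\cG_{k})-\bE(a(x)\mid\cG_{0})\big]\,dx.
$$
This is a martingale with bounded stationary differences, and
$|M_{k}-A(k)|\leq N$. Set
$$
\alpha^{2}=v\,\bE M_{1}^{2}=v\lim_{k\to\infty}k^{-1}\Var A(k),
$$
which is unchanged by reflection. If $\alpha=0$, then $M=0$ and $G$ is
bounded.

Let $A_{k}$ and $\Phi_{k}$ be the values of $A(k)$ and $\Phi(k)$
computed after replacing $\xi$ by $\xi_{-}$ outside $[0,k]$. They differ
from $A(k)$ and $\Phi(k)$ by at most $N$. Hence the stopping time
$$
\tau(p)=\min\{k\geq0:\Phi_{k}\geq\gamma p\}
$$
increases with $p$ and satisfies $|\tau(p)-X(p)|\leq N$. The variables
$G(p)$, $A_{\tau(p)}$, and $M_{\tau(p)}$ are within $N$ of each other.
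Since $\tau(p)\leq N(1+p)$, we have $\bE M_{\tau(p)}=0$, and Azuma's
inequality gives \eqref{tail} for $s=0$. Applied to $X-vs$, this shows
that $\bE|\tau(p)-vp|\leq N\sqrt{1+p}$. Therefore
$$
\bE M_{\tau(p)}^{2}=\bE\sum_{k\leq\tau(p)}(M_{k}-M_{k-1})^{2}
=\alpha^{2}p+O(\sqrt{1+p}).
$$
Thus $\|M_{\tau(p)}\|_{2}=\alpha\sqrt p+O(1)$; for $\alpha=0$ this holds
because $M=0$.

Now let $I=[s,s']$. The process $\xi(\tau(s)+1+x)$, $x\geq0$, is
independent of $\cG_{\tau(s)}$ and has the law of $\xi(x)$, $x\geq0$.
For $|I|\geq N_{0}$, evaluate the functional $A_{\tau(|I|-N_{0})}$ on
this process, subtract its mean, and call the result $G_{I}$. For
$|I|<N_{0}$ put $G_{I}=0$. The functional uses the medium only up to a
stopping time that is within $N$ of $X(s'-N_{0})$, with $N$ independent
of $N_{0}$. If $N_{0}$ is large, this stopping time does not exceed
$\tau(s')$. Then $G_{I}$ is $\cG_{\tau(s')}$-measurable and independent
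of $\cG_{\tau(s)}$, which gives the independence in (i). By locality,
$|G(s')-G(s)-G_{I}|\leq N$. The remaining estimates in (i) follow from
those for $M_{\tau(p)}$.

Finally, split $I$ into $\lfloor|I|^{1/3}\rfloor$ equal parts. By (i)
and Lyapunov's theorem we obtain the limit theorem in (ii). The formula
for $\alpha^{2}$ also follows from (i).
\end{proof}

The last lemma approximates $G$ by a Wiener process with an error that
is small near \emph{both} ends of an interval. We use the notation
\eqref{bridge}. For $G=U$ we have $\alpha=\beta\sigma$.

\begin{lemma}\label{lapprox}
Let $[s_{0},s_{0}+L]$, $L\geq8$, lie on one side of the origin. On an
extension of the probability space there is a Wiener process $W$ on
$[0,L]$ such that $\Lambda(s)=G(s_{0}+s)-G(s_{0})-\alpha W_{s}$
satisfies
$$
\bE\sup_{1\leq s\leq L-1}\omega(s)^{-4/5}|\Lambda^{\circ}(s)|\leq N,
$$
with $N$ independent of $s_{0}$ and $L$. The process $W$ is a function
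of the variables $G_{I}$, with $I$ in a nonrandom partition of
$[s_{0},s_{0}+L]$, and of auxiliary variables independent of the medium.
\end{lemma}

\begin{proof}
If $\alpha=0$, take $W$ independent of the medium. Let $\alpha>0$, and
choose the integer $J$ with $8^{J+1}\leq L<8^{J+2}$. Starting from each
end, lay off groups of ranks $j=0,1,\dots,J$. A group of rank $j$
consists of $2^{j}$ consecutive intervals of length $4^{j}$. Split the
remaining middle part into $2^{J}$ equal intervals, and count it as one
more group of rank $J$.

By Lemma \ref{lblocks}, in a group of rank $j\geq j_{0}$ the variables
$2^{-j}G_{I}$ satisfy the hypotheses of Theorem \ref{tsakh}, with
$j_{0}$ and $K$ fixed. Apply that theorem independently in each such
group. We obtain independent standard Gaussian variables $\zeta_{I}$
such that the largest absolute partial sum of
$G_{I}-\|G_{I}\|_{2}\zeta_{I}$ in the group has mean at most
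$N(1+j)2^{j}$. For $j<j_{0}$ take the $\zeta_{I}$ independent of
everything else. Let $W$ have increments $\sqrt{|I|}\,\zeta_{I}$, and
fill in with independent Brownian bridges.

The oscillation of $\Lambda$ over a group of rank $j$ has mean at most
$N(1+j)2^{j}$. Indeed, there are three errors besides the one just
estimated. Replacing the increments of $G$ by the $G_{I}$ costs at most
$N2^{j}$. Replacing $\|G_{I}\|_{2}$ by $\alpha\sqrt{|I|}$ costs at most
$N\sum|\zeta_{I}|$. By \eqref{tail}, the largest oscillation of $G$ or
$W$ over a single interval of the group has mean at most $N(1+j)2^{j}$.

Let $\Xi$ be the sum, over all groups, of the oscillation of $\Lambda$
multiplied by $8^{-2j/5}$. Since $8^{2/5}>2$, we have $\bE\Xi\leq N$.
For $1\leq s\leq L$
$$
|\Lambda(s)|+|\Lambda(L)-\Lambda(L-s)|\leq N\Xi s^{2/5}.
$$
By \eqref{bridge} this gives $|\Lambda^{\circ}|\leq N\Xi\omega^{4/5}$ on
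$[1,L-1]$.
\end{proof}

\end{document}
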